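\documentclass[12pt]{amsproc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\sF}{\mathsf F}
\newcommand{\sJ}{\mathsf J}
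\newcommand{\IIone}{\mathrm{II}_1}
\newcommand{\IIinf}{\mathrm{II}_\infty}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\Mult}{Mult}

\title[Calkin algebras of $\IIinf$ factors]{Trace-norm rigidity for Calkin algebras of\\ $\IIinf$ factors and stable coronas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a factor of type $\IIinf$ with separable predual is determined by its Calkin algebra, the quotient by the norm-closed ideal generated by the finite projections. The proof is carried out in $\mathsf{ZFC}$ and assumes neither amenability nor Ulam stability. An isomorphism between two such quotients determines an isomorphism between the factors, functorially and uniquely up to approximate unitary equivalence. In particular, the automorphisms of the quotient rescale the Breuer index exactly by the elements of the fundamental group. The main step uses property~(T) to produce an isomorphism of tracial reduced powers that is invariant under reindexing. As an application, the stable corona of a separable, simple, unital, exact, monotracial $C^*$-algebra with strict comparison determines its tracial von Neumann algebra up to stable isomorphism.
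\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

De Bondt and Thom showed in~\cite{DBT} that, under $\mathrm{OCA}+\mathrm{MA}_{\aleph_1}(\sigma\text{-linked})$, every isomorphism between tracial reduced products of matrix algebras comes from the matrix algebras themselves. Their theorem belongs to a programme, surveyed in~\cite{FGVV}, which asks how much of an algebra can be recovered from its quotient by a small ideal. Two difficulties arise when one replaces matrix algebras by arbitrary $\IIone$ factors. The method requires Ulam stability in the trace norm, which is available for matrix algebras and for the hyperfinite factor~\cite{AT}. It also requires forcing axioms, and these cannot be omitted. Under the continuum hypothesis, elementarily equivalent $\IIone$ factors with separable preduals have isomorphic tracial reduced powers~\cite{FaSh,Gha}, and every elementary equivalence class contains continuum many non-isomorphic such factors~\cite{FHS}.

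We show that both difficulties disappear if one takes a quotient of all of $M\vt B(\ell^2)$ instead of its diagonal subalgebra $\ell^\infty(M)$. Let $\cM$ be a factor of type $\IIinf$, and let $J(\cM)$ be the norm-closed ideal generated by its finite projections. The simple $C^*$-algebra
\[
Q(\cM):=\cM/J(\cM)
\]
is the \emph{Calkin algebra} of $\cM$, which underlies Breuer's Fredholm theory~\cite{Bre}. Our main result, Theorem~\ref{thm:main}, is that for all $\IIinf$ factors $\cM$ and $\cN$ with separable preduals,
\[
Q(\cM)\cong Q(\cN)\quad\Longleftrightarrow\quad \cM\cong\cN .
\]
This is a theorem of $\mathsf{ZFC}$. The isomorphism on the right is obtained functorially from the one on the left, up to approximate unitary equivalence. Corollary~\ref{cor:aut} draws the consequences for automorphisms: there is a canonical surjective homomorphism
\[
\Aut(Q(\cM))\longrightarrow \Aut(\cM)/\overline{\Inn}(\cM),
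\]
and the automorphisms of $Q(M\vt B(\ell^2))$ multiply the Breuer index by exactly the numbers in the fundamental group of $M$.

The corresponding question for coronas of separable simple $C^*$-algebras goes back to Sakai. Elliott answered it for matroid algebras~\cite{Ell74}, and there are results for other classifiable algebras, partly under forcing axioms~\cite{Vig}. The closest earlier work is due to Farah~\cite{Far} and Farah--Szab\'o~\cite{FaSz}. They used representations of property~(T) groups to prove in $\mathsf{ZFC}$ that a stable corona detects tensorial absorption of strongly self-absorbing $C^*$-algebras, and hence distinguishes these algebras from each other. The use of such representations in the Calkin algebra originates with Wassermann~\cite{Was}, and the idea of counting their multiplicities in an extension is due to Manuilov and Thomsen~\cite{MT}. We build on these ideas. Since no classification of $\IIone$ factors is available, we have to construct the isomorphism directly.

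The construction passes through tracial reduced powers. We first isolate the properties of an isomorphism of reduced powers that make it descend to the factors.

\begin{notation}\label{not:power}
All isomorphisms preserve the involution. Let $M$ be a $\IIone$ factor with tracial state $\tau$, and put $\|x\|_2=\tau(x^*x)^{1/2}$. Its \emph{tracial reduced power} is
\[
M_\infty:=\ell^\infty(M)\big/\{(x_k)_k:\|x_k\|_2\to0\}.
\]
We write $[x_k]_k$ for the class of $(x_k)_k$ and identify $M$ with the constant sequences. By polar decomposition, every unitary of $M_\infty$ is represented by a sequence of unitaries. A set $Z\subseteq\bbN$ gives a central projection $1_Z\in M_\infty$. A strictly increasing map $\eta\colon\bbN\to\bbN$ gives a surjective $*$-homomorphism
\[
R_\eta\colon M_\infty\to M_\infty,\qquad R_\eta([x_k]_k)=[x_{\eta(k)}]_k,
\]
whose kernel is $1_{\bbN\setminus\eta(\bbN)}M_\infty$.
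\end{notation}

Let $\Phi\colon M_\infty\to N_\infty$ be an isomorphism. We consider two conditions on $\Phi$.

\begin{enumerate}
\item[(CR)] \textbf{Coordinate recognition.} If $\Phi([x_k]_k)=[y_k]_k$, then $\tau(x_k)-\tau(y_k)\to0$.
\end{enumerate}
This implies $\Phi(1_Z)=1_Z$ for all $Z\subseteq\bbN$. Hence for each $\eta$ there is a unique isomorphism $\Phi^\eta\colon M_\infty\to N_\infty$ with $\Phi^\eta\circ R_\eta=R_\eta\circ\Phi$.
\begin{enumerate}
\item[(RI)] \textbf{Reindexing invariance.} For all strictly increasing $\eta,\zeta\colon\bbN\to\bbN$ and every countable set $X\subseteq M_\infty$, there is a unitary $v\in N_\infty$ with
\[
\Phi^\zeta(x)=v\,\Phi^\eta(x)\,v^*\qquad(x\in X).
\]
\end{enumerate}

The next lemma is the trace-norm version of a known argument. It combines intertwining through reparametrizations, as in Gabe's work~\cite{Gab}, with Elliott's approximate intertwining~\cite{Ell10}.

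\begin{lemma}\label{lem:template}
Let $M$ and $N$ be $\IIone$ factors with separable preduals, and let $\Phi\colon M_\infty\to N_\infty$ be an isomorphism satisfying \emph{(CR)} and \emph{(RI)}. Then there are an isomorphism $\theta\colon M\to N$ and a unitary $v\in N_\infty$ such that $\Phi(x)=v\theta(x)v^*$ for all $x\in M$.
\end{lemma}

\begin{proof}
Let $(x^i)_{i\ge1}$ be $\|\cdot\|_2$-dense in the unit ball of $M$, and represent $\Phi(x^i)$ by contractions $(y^i_k)_k$. On sequences $y=(y^i)_i$ of contractions in $N$, consider the pseudometric
\[
d(y,z)=\inf_{u\in\U(N)}\sum_i2^{-i}\|u^*y^iu-z^i\|_2 .
\]
It is complete, being the orbit pseudometric of an isometric action on a complete metric space. Put $y_k=(y_k^i)_i$. By (RI), we have $d(y_{\eta(k)},y_{\zeta(k)})\to0$ for all strictly increasing $\eta$ and $\zeta$. Thus $(y_k)_k$ is Cauchy, and there are unitaries $v_k\in N$ such that $(v_k^*y^i_kv_k)_k$ converges for every $i$. Put $v=[v_k]_k$. By (CR), $\Phi$ preserves the norm $\limsup_k\|x_k\|_2$. It follows that $\theta_1(x):=v^*\Phi(x)v$ lies in $N$ for every $x\in M$, so $\theta_1\colon M\to N$ is a trace-preserving embedding.

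The inverse of $\Phi$ satisfies (CR), and it also satisfies (RI). Indeed, if $y=\Phi^\eta(x)$ and $\Phi^\zeta(x)=uyu^*$, then $(\Phi^\zeta)^{-1}(y)=w^*xw$ with $w=(\Phi^\zeta)^{-1}(u)$. We therefore obtain an embedding $\theta_2\colon N\to M$ in the same way. The compositions $\theta_2\theta_1$ and $\theta_1\theta_2$ are implemented by unitaries of $M_\infty$ and $N_\infty$, so both are pointwise limits of inner automorphisms.

We can now choose recursively unitary conjugates $\varphi_n$ of $\theta_1$ and $\psi_n$ of $\theta_2$, together with increasing finite sets $X_n$ and $Y_n$ whose unions are dense in the unit balls of $M$ and $N$, such that $\varphi_n(X_n)\subseteq Y_n$, $\psi_n(Y_n)\subseteq X_{n+1}$, and
\[
\|\psi_n\varphi_n(x)-x\|_2<2^{-n}\quad(x\in X_n),\qquad
\|\varphi_{n+1}\psi_n(y)-y\|_2<2^{-n}\quad(y\in Y_n).
\]
Then $\varphi_{n+1}$ is within $2^{1-n}$ of $\varphi_n$ on $X_n$, and $\psi_{n+1}$ is within $2^{1-n}$ of $\psi_n$ on $Y_n$. The two sequences converge pointwise to mutually inverse isomorphisms. The limit $\theta$ of $(\varphi_n)_n$ is conjugate to $\theta_1$ by a unitary of $N_\infty$, which proves the lemma.
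\end{proof}

Our task is to obtain such a map $\Phi$ from an arbitrary isomorphism $\alpha\colon Q(\cM)\to Q(\cN)$, which need not respect any diagonal subalgebra. We label the coordinates by inequivalent irreducible representations of a property~(T) group. These labels can still be read after applying $\alpha$, and the Breuer index shows that each occurs with the correct multiplicity. This gives $\Phi$ and (CR). To prove (RI), we use that all coordinates of $\Phi$ agree with $\alpha$ modulo $J(\cN)$, up to unitary conjugation. Moving a finite corner far enough out in $\cN$ then produces approximate intertwiners between different coordinates.

Section~\ref{sec:intertwiners} explains how to pass from approximate intertwiners to unitaries. Section~\ref{sec:kazhdan} contains the estimates that use property~(T). The main theorem is proved in Section~\ref{sec:calkin}, and Section~\ref{sec:coronas} applies it to stable coronas of $C^*$-algebras.

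\section{Approximate intertwiners in trace norm}\label{sec:intertwiners}

In this section $N$ is a $\IIone$ factor, and $\|x\|_p=\tau(|x|^p)^{1/p}$. We prove a criterion for an automorphism of $N_\infty$ to be inner on countable sets.

\begin{definition}\label{def:family}
Let $y=(y^1,\dots,y^r)$ and $z=(z^1,\dots,z^r)$ be tuples of self-adjoint contractions in $N$, and let $\delta>0$. A \emph{$\delta$-intertwining family} for $(y,z)$ is a finite family $(w_n)_n$ in $N$ such that
\[
\sum_nw_n^*w_n\le1,\qquad \sum_n\|w_n\|_2^2\ge1-\delta,\qquad
\sum_{i,n}\|y^iw_n-w_nz^i\|_2^2\le\delta .
\]
Its \emph{density} is $\sum_nw_nw_n^*$.
\end{definition}

The following lemma is a variant of Haagerup's theorem on $\delta$-related tuples~\cite{Haa}. We give a proof of the form that we need.

\begin{lemma}\label{lem:haagerup}
Let $y_k,z_k$ be $r$-tuples of self-adjoint contractions in $N$. Suppose that there are $\delta_k$-intertwining families for $(y_k,z_k)$ with densities $h_k$, where $\delta_k\to0$ and $\|h_k-1\|_1\to0$. Then there are unitaries $v_k\in N$ with $\|y^i_kv_k-v_kz^i_k\|_2\to0$ for all $i$.
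\end{lemma}

\begin{proof}
Denote the families by $(w_{k,n})_n$ and put $e_k=1_{[0,2]}(h_k)$. We have
\[
\sum_n\|(1-e_k)w_{k,n}\|_2^2=\tau((1-e_k)h_k)\le2\|h_k-1\|_1\to0 .
\]
After replacing $w_{k,n}$ by $e_kw_{k,n}$ and changing $\delta_k$, we may therefore assume $h_k\le2$.

It suffices to show, for every free ultrafilter $\cU$ on $\bbN$, that the resulting tuples $y,z$ in the tracial ultrapower $N^\cU$ are unitarily conjugate. Let $\mathcal D$ be the commutant of the elements $\diag(y^i,z^i)$ in $\Mat_2(N^\cU)$. We must show that the matrix units $e_{11}$ and $e_{22}$ are equivalent in $\mathcal D$. Suppose they are not. Then their center-valued traces differ, so $\mathcal D$ has a central projection $\diag(a,b)$ with $\tau(a)\ne\tau(b)$. Passing to its complement if necessary, we may assume $\tau(a)-\tau(b)=2c>0$.

Represent $a$ and $b$ by projections $a_k$ and $b_k$, and put $w'_{k,n}=a_kw_{k,n}(1-b_k)$. For $\cU$-almost all $k$,
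\[
\sum_n\|w'_{k,n}\|_2^2\ge\tau(a_kh_k)-\tau(b_k)\ge c .
\]
Omitting the indices, we have
\[
yw'-w'z=[y,a]w(1-b)+a(yw-wz)(1-b)-aw[z,b].
\]
Since $\sum_nw_{k,n}w_{k,n}^*\le2$ and $\sum_nw_{k,n}^*w_{k,n}\le1$, there are $\varepsilon_k>0$ with $\lim_\cU\varepsilon_k=0$ and $\sum_{i,n}\|y_k^iw'_{k,n}-w'_{k,n}z_k^i\|_2^2\le\varepsilon_k^2$.

Let $(\lambda_n)_n$ be independent random variables, uniformly distributed on the unit circle. Put $\xi_k=\sum_n\lambda_nw'_{k,n}$ and $\Delta_k=\sum_i\|y^i_k\xi_k-\xi_kz^i_k\|_2^2$. Then $\bbE\|\xi_k\|_2^2\ge c$, $\bbE\Delta_k\le\varepsilon_k^2$, and
\[
\bbE\|\xi_k\|_4^4\le\Big\|\sum_nw'^{\,*}_{k,n}w'_{k,n}\Big\|_2^2+\Big\|\sum_nw'_{k,n}w'^{\,*}_{k,n}\Big\|_2^2\le5 .
\]
We can thus fix values of the $\lambda_n$ for which
\[
\|\xi_k\|_2^2-\frac c{10}\|\xi_k\|_4^4-\frac{\Delta_k}{\varepsilon_k}\ge\frac c2-\varepsilon_k .
\]
As $\|\xi_k\|_2\le\|\xi_k\|_4$, it follows for $\cU$-almost all $k$ that
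\[
\|\xi_k\|_2^2\ge c/4,\qquad\|\xi_k\|_4^2\le10/c,\qquad\Delta_k\le10\varepsilon_k/c .
\]
By the $L^4$-bound, $(\xi_k)_k$ is a uniform $\|\cdot\|_2$-limit of norm-bounded sequences, so it defines a vector $\xi\in L^2(N^\cU)$. This vector is nonzero and satisfies $\xi=a\xi(1-b)$ and $y^i\xi=\xi z^i$. Its polar part $v$ has the same properties. In particular $v\otimes e_{12}\in\mathcal D$, and centrality gives $av=vb$. But then $v=av(1-b)=0$, a contradiction.
\end{proof}

The families that we construct later come with no control on their densities. A separation argument removes the need for it.

\begin{theorem}\label{thm:inner}
Let $G$ be an automorphism of $N_\infty$ satisfying \emph{(CR)}. Suppose that, for every $r$ and all $r$-tuples $y_k,z_k$ of self-adjoint contractions with $G([y^i_k]_k)=[z^i_k]_k$, there are $\delta_k$-intertwining families for $(y_k,z_k)$ with $\delta_k\to0$. Then $G$ agrees with an inner automorphism on every countable subset of $N_\infty$.
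\end{theorem}

\begin{proof}
Fix such tuples $y_k,z_k$, and fix $\delta>0$. Let $C_k$ be the set of densities of $\delta$-intertwining families for $(y_k,z_k)$. It is nonempty for large $k$. It is convex, since two families can be multiplied by $\sqrt s$ and $\sqrt{1-s}$ and then concatenated.

We claim that the $\|\cdot\|_1$-distance from $1$ to $C_k$ tends to zero. Otherwise, the Hahn--Banach theorem gives $c>0$ and self-adjoint contractions $y^0_k\in N$ such that, for infinitely many $k$,
\begin{equation}\label{eq:separate}
\tau(y^0_k)-\tau(y_k^0h)\ge c\qquad(h\in C_k).
\end{equation}
Represent $G([y^0_k]_k)$ by self-adjoint contractions $z^0_k$, and apply the hypothesis to the tuples extended by $y^0_k$ and $z^0_k$. We obtain $\delta_k$-intertwining families $(w_{k,n})_n$ whose densities $h_k$ lie in $C_k$ for large $k$. The Cauchy--Schwarz inequality gives
\[
|\tau(y^0_kh_k)-\tau(z^0_k)|=\Big|\sum_n\tau(w_{k,n}^*y_k^0w_{k,n})-\tau(z_k^0)\Big|\le\sqrt{\delta_k}+\delta_k .
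\]
Since $\tau(y_k^0)-\tau(z_k^0)\to0$ by (CR), this contradicts \eqref{eq:separate}.

Letting $\delta$ tend to zero slowly with $k$, we obtain the hypothesis of Lemma~\ref{lem:haagerup}. Hence $G$ is inner on every finite set. For a countable set $\{x^1,x^2,\dots\}$, choose sequences of unitaries $(v_{r,k})_k$ implementing $G$ on $\{x^1,\dots,x^r\}$. Then $[v_{r(k),k}]_k$ implements $G$ on the whole set, provided $r(k)\to\infty$ sufficiently slowly.
\end{proof}

\section{Kazhdan projections modulo compact operators}\label{sec:kazhdan}

From now on, every $\IIinf$ factor has separable predual and comes with a faithful normal semifinite trace $\Tr$. Let $\cN$ be such a factor. Matrices over $\cN$ carry the unnormalized extension of the trace. For a possibly rectangular matrix $a$, we put
\[
\|a\|_2=\Tr(a^*a)^{1/2},\qquad n_\varepsilon(a)=\Tr\big(1_{(\varepsilon,\infty)}(|a|)\big),\qquad \rk(a)=n_0(a).
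\]
Recall that $n_\varepsilon(a^*)=n_\varepsilon(a)$, that $n_{\varepsilon+\varepsilon'}(a+b)\le n_\varepsilon(a)+n_{\varepsilon'}(b)$, and that multiplication by contractions does not increase $n_\varepsilon$. The ideal $J(\cN)$ is the norm closure of the elements of finite rank. We denote classes modulo $J(\cN)$ by a dot.

A bounded sequence $(a_k)_k$ of matrices over $\cN$ is \emph{null} if $n_\varepsilon(a_k)\to0$ for every $\varepsilon>0$. When the ranks are bounded, this is equivalent to $\|a_k\|_2\to0$. In any product of matrix algebras over $\cN$, the null sequences form a closed two-sided ideal.

Fix $\Gamma=\mathrm{SL}_3(\bbZ)$ and a finite generating set $S$. By property~(T), see~\cite{BHV}, there is $\kappa>0$ such that, for every unitary representation $\pi$ of $\Gamma$,
\begin{equation}\label{eq:gap}
\operatorname{spec}\Big(\sum_{s\in S}|1-\pi(s)|^2\Big)\subseteq\{0\}\cup[\kappa,\infty).
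\end{equation}
The finite quotients of $\Gamma$ have irreducible representations of unbounded dimension. We fix irreducible representations $\rho_k\colon\Gamma\to\U(d_k)$ such that $d_1<d_2<\cdots$ and
\begin{equation}\label{eq:growth}
(d_1+\dots+d_{k-1})/d_k\to0 .
\end{equation}
Let $\cA$ be the quotient of $\prod_k\Mat_{d_k}(\cN)$ by the null sequences. We regard $\cN$ as a subalgebra of $\cA$ through $b\mapsto[b\otimes1_{d_k}]_k$. The aim of this section is the following result.

\begin{theorem}\label{thm:kazhdan}
Let $\pi\colon\Gamma\to\U(Q(\cN))$ be a homomorphism, and suppose that $\pi(s)$ lifts to a unitary $U_s\in\cN$ for each $s\in S$. Put $\gamma=\kappa/100$ and
\[
D_k=\sum_{s\in S}\big|1-U_s\otimes\overline{\rho_k(s)}\big|^2,\qquad P_k=1_{[0,\gamma]}(D_k).
\]
Let $D=[D_k]_k$ and $P=[P_k]_k$ be the corresponding elements of $\cA$. Then:
\begin{enumerate}
\item[(i)] $\dot P_k=1_{\{0\}}(\dot D_k)$ for every $k$;
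\item[(ii)] $DP=0$, and $bP=0$ for every $b\in J(\cN)$;
\item[(iii)] the unital completely positive map $Q(\cN)\to P\cA P$, $\dot b\mapsto PbP$, is invariant under conjugation by $\pi(\Gamma)$ and multiplicative on the commutant of $\pi(\Gamma)$.
\end{enumerate}
\end{theorem}

The proof rests on the fact that an almost invariant column is spread evenly over a projection of large trace. For a column $v=(t_1,\dots,t_d)^{\mathsf T}$ over $\cN$, we write $v^\sharp=(t_1,\dots,t_d)$ for the row with the same entries. This operation preserves $\|\cdot\|_2$.

\begin{lemma}\label{lem:flat}
Let $v$ be a column of length $d_k$ such that $q=v^*v$ is a finite projection, and let $w$ be the polar part of the row $v^\sharp$. Then $w=w(q\otimes1_{d_k})$, and
\[
\big\|v^\sharp-d_k^{-1/2}w\big\|_2^2\le\frac4\kappa\Tr(v^*D_kv).
\]
\end{lemma}

\begin{proof}
Write $d=d_k$, $\rho=\rho_k$ and $T=v^\sharp$. Since $v=vq$, we have $|T|\in\Mat_d(q\cN q)$, which gives the first assertion. Comparing entries shows that
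\[
\varepsilon:=\Tr(v^*D_kv)=\sum_{s\in S}\|U_sT-T\rho(s)\|_2^2 .
\]
We have $|U_sT|=|T|$ and $|T\rho(s)|=\rho(s)^*|T|\rho(s)$. The Araki--Yamagami inequality $\||a|-|b|\|_2\le\sqrt2\|a-b\|_2$ therefore gives
\[
\sum_{s\in S}\big\|\rho(s)^*|T|\rho(s)-|T|\big\|_2^2\le2\varepsilon .
\]
Let $h\in q\cN q$ be the average of the diagonal entries of $|T|$. By Schur's lemma, $h\otimes1$ is the orthogonal projection of $|T|$ onto the vectors fixed by $\Ad\rho$. Thus \eqref{eq:gap} gives
\[
\Tr(q)-d\Tr(h^2)=\big\||T|-h\otimes1\big\|_2^2\le2\varepsilon/\kappa .
\]
The average of the diagonal entries of $|T|^2$ is $q/d$, so $h^2\le q/d$ by the Kadison--Schwarz inequality. As $h\ge0$, this implies $dh^2\le\sqrt d\,h$. Consequently,
\[
\big\||T|-d^{-1/2}q\otimes1\big\|_2^2=2\Tr(q)-2\sqrt d\Tr(h)\le2\big(\Tr(q)-d\Tr(h^2)\big)\le4\varepsilon/\kappa .
\]
Multiplication by $w$ on the left finishes the proof.
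\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kazhdan}]
By \eqref{eq:gap}, the spectrum of $\dot D_k$ lies in $\{0\}\cup[\kappa,\infty)$. The function $1_{[0,\gamma]}$ lies between two continuous functions that agree with $1_{\{0\}}$ on this set. This proves (i).

Put $\Pi_k=1_{[0,2\gamma]}(D_k)$ and $\Pi=[\Pi_k]_k$. We claim that
\begin{equation}\label{eq:half}
\|f\Pi\|\le\tfrac12\qquad\text{for every finite projection }f\in\cN .
\end{equation}
Otherwise there is $c>0$ with $n_{1/2}((f\otimes1)\Pi_k)\ge c$ for infinitely many $k$. For these $k$, the corresponding spectral projection has a subprojection of trace $c$. Write it as $vv^*$ for a column $v$. Then $\|(f\otimes1)v\|_2\ge\frac12\sqrt c$ and $\Tr(v^*D_kv)\le2\gamma c$. Lemma~\ref{lem:flat} yields
\[
\tfrac12\sqrt c\le\|fv^\sharp\|_2\le\sqrt{\Tr(f)/d_k}+\sqrt{8\gamma c/\kappa}\le\sqrt{\Tr(f)/d_k}+\tfrac13\sqrt c ,
\]
which is false for large $k$. This proves \eqref{eq:half}.

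Let $\mathcal B\subseteq\cA$ consist of the classes of bounded sequences of scalar matrices. It commutes with $\cN$. Let $\mathcal C=C^*(\cN,\mathcal B)$, and let $I$ be the closed linear span of $J(\cN)\mathcal B$. Then $D\in\mathcal C$, the subspace $I$ is an ideal of $\mathcal C$, and the finite projections of $\cN$ form an approximate unit for $I$.

Choose a continuous function $g$ that equals $1$ on $[0,\gamma]$ and vanishes on $[2\gamma,\infty)$. If $x\in I$, then $y=g(D)x$ lies in $I$ and satisfies $\Pi y=y$. By \eqref{eq:half},
\[
\|y\|=\lim_f\|f\Pi y\|\le\tfrac12\|y\|,
\]
so $y=0$. Thus $g(D)I=0$, and hence $PI=IP=0$. In $\mathcal C/I$, the elements $U_s\,[\overline{\rho_k(s)}]_k$ come from a unitary representation of $\Gamma$. By \eqref{eq:gap}, we get $Dg(D)\in I$. Therefore $DP=Dg(D)P=0$, which proves (ii).

By (ii), the map in (iii) is well defined. The identity $DP=0$ also implies $U_sP=\beta_s^*P$, where $\beta_s=[\overline{\rho_k(s)}]_k\in\mathcal B$. Hence, for $b\in\cN$,
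\[
PU_s^*bU_sP=P\beta_sb\beta_s^*P=PbP .
\]
Finally, suppose that $\dot b$ commutes with $\pi(\Gamma)$. Then $[b,D]\in I$, so $DbP=bDP=0$. Since $D\ge\gamma(1-P)$, we obtain $(1-P)bP=0$. The same holds for $b^*$. Thus $b$ commutes with $P$, and (iii) follows.
\end{proof}

\section{Calkin algebras of \texorpdfstring{$\IIinf$}{II-infinity} factors}\label{sec:calkin}

\subsection{Preliminaries and definitions}\label{sec:prelim}

We recall the index theory of~\cite{Bre}. If $\dot a\in Q(\cM)$ is unitary, then the kernel projections of $a$ and $a^*$ are finite, and
\[
\ind(\dot a)=\Tr(\ker a)-\Tr(\ker a^*)
\]
defines a surjective homomorphism $\U(Q(\cM))\to\bbR$. A unitary has index zero exactly when it lifts to a unitary of $\cM$, that is, exactly when it has the form $e^{ih}$ with $h$ self-adjoint. This property is preserved by isomorphisms. Hence for every isomorphism $\alpha\colon Q(\cM)\to Q(\cN)$ there is an additive bijection $\lambda_\alpha\colon\bbR\to\bbR$ with
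\[
\ind(\alpha(u))=\lambda_\alpha(\ind(u))\qquad(u\in\U(Q(\cM))).
\]

Let $\cM_\infty$ be the quotient of $\ell^\infty(\cM)$ by the null sequences. If $p\in\cM$ is a nonzero finite projection and $M=p\cM p$, then $p\cM_\infty p$ is the tracial reduced power $M_\infty$. We define $1_Z$ and $R_\eta$ on $\cM_\infty$ as in Notation~\ref{not.not1}. We shall use the two-sided ideals
\[
\sF(\cM)=\big\{[x_k]_k:\sup\nolimits_k\rk(x_k)<\infty\big\},\qquad
\sJ(\cM)=\big\{[x_k]_k:x_k\in J(\cM)\text{ for all }k\big\}.
\]

\begin{definition}\label{def:lifting}
Let $\alpha\colon Q(\cM)\to Q(\cN)$ be an isomorphism. An \emph{asymptotic lifting} of $\alpha$ is a unital $*$-homomorphism $\Phi\colon\ell^\infty(\cM)\to\cN_\infty$ with the following properties.
\begin{enumerate}
\item[(L1)] There are unitaries $u_k\in Q(\cN)$ such that, for every $x=(x_k)_k$, the element $\Phi(x)$ has a representative $(y_k)_k$ with $\dot y_k=u_k\alpha(\dot x_k)u_k^*$ for all $k$.
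\item[(L2)] Every element of $\sF(\cN)$ is the image of a sequence of bounded rank.
\item[(L3)] For every $y\in\sJ(\cN)$ there is $x\in\ell^\infty(J(\cM))$ with $y=y\Phi(x)$.
\end{enumerate}
\end{definition}

The first condition alone implies coordinate recognition.

\begin{lemma}\label{lem:coordinates}
Let $\Phi\colon\ell^\infty(\cM)\to\cN_\infty$ be a unital $*$-homomorphism satisfying \emph{(L1)}.
\begin{enumerate}
\item[(i)] $\Phi(1_Z)=1_Z$ for every $Z\subseteq\bbN$.
\item[(ii)] The map $\lambda_\alpha$ is multiplication by a number $t_\alpha>0$. If $(p_k)_k$ is a sequence of finite projections, then its image is represented by projections $q_k$ with $\Tr(q_k)=t_\alpha\Tr(p_k)$.
\item[(iii)] The kernel of $\Phi$ consists exactly of the null sequences.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (L1), the projection $e=1_{\bbN\setminus Z}\Phi(1_Z)$ lies in $\sJ(\cN)$. By functional calculus, it is represented by finite projections $e_k$. The map $a\mapsto1_{\bbN\setminus Z}\Phi(1_Za)$ is a unital $*$-homomorphism from $\cM$ to $e\cN_\infty e$. This corner therefore contains two isometries $a,b$ with orthogonal ranges. The row $(a,b)$ satisfies
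\[
(a,b)^*\,e\,(a,b)=\diag(e,e).
\]
Thus $(\diag(e_k,e_k))_k$ differs by a null sequence from matrices of rank at most $\Tr(e_k)$. Applying $n_{1/2}$ gives $2\Tr(e_k)\le\Tr(e_k)+o(1)$, so $e=0$. The same holds for the complement of $Z$, and (i) follows.

(ii) Choose isometries $V_k\in\cM$ with $1-V_kV_k^*=p_k$. Let $(W_k)_k$ represent $\Phi((V_k)_k)$ as in (L1). Then $\ind(\dot W_k)=-\lambda_\alpha(\Tr(p_k))$. The sequence $(|W_k|-1)_k$ is null. Hence $\Tr(\ker W_k)\to0$, and the polar parts of the $W_k$ represent the same element as $(W_k)_k$. It follows that $\Phi((p_k)_k)$ is represented by the projections $\ker W_k^*$, whose traces are
\[
\lambda_\alpha(\Tr(p_k))+\Tr(\ker W_k).
\]
Constant sequences $(p_k)_k$ show that $\lambda_\alpha$ is nonnegative on $[0,\infty)$. Being additive and bijective, it is multiplication by some $t_\alpha>0$. For a general sequence, take $q_k\le\ker W_k^*$ of trace $t_\alpha\Tr(p_k)$.

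(iii) Let $x$ be null and let $\varepsilon>0$. The traces of $p_k=1_{(\varepsilon,\infty)}(|x_k|)$ tend to zero. By (i) we may discard finitely many terms, and then (ii) gives $\Phi((p_k)_k)=0$. Hence $\|\Phi(x)\|\le\varepsilon$. Conversely, if $x$ is not null, there are $\varepsilon>0$ and finite projections $p_k$ with $\varepsilon p_k\le|x_k|$ whose traces do not tend to zero. Then $\Phi(x)\ne0$ by (ii).
\end{proof}

We henceforth regard an asymptotic lifting as an injective map $\Phi\colon\cM_\infty\to\cN_\infty$. It maps $\sF(\cM)$ onto $\sF(\cN)$ and $\sJ(\cM)$ into $\sJ(\cN)$.

\begin{remark}\label{rem:operations}
We record three operations on asymptotic liftings.
\begin{enumerate}
\item[(a)] \emph{Passing to corners.} Let $p\in\cM$ and $q\in\cN$ be nonzero finite projections with $\Tr(q)=t_\alpha\Tr(p)$. Conjugating $\Phi$ by a sequence of unitaries of $\cN$ gives another asymptotic lifting, and by Lemma~\ref{lem:coordinates} we can arrange $\Phi(p)=q$ in this way. Then $\Phi$ restricts to an isomorphism $(p\cM p)_\infty\to(q\cN q)_\infty$. It satisfies (CR) for sequences of projections by Lemma~\ref{lem:coordinates}(ii), and hence for all sequences by the spectral theorem.
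\item[(b)] \emph{Reindexing.} By Lemma~\ref{lem:coordinates}(i), there is a unique map $\Phi^\eta$ with $\Phi^\eta\circ R_\eta=R_\eta\circ\Phi$. It is an asymptotic lifting of the same isomorphism $\alpha$. Indeed, (L1) holds with the unitaries $u_{\eta(k)}$, and $R_\eta$ maps each of the ideals $\sF$ and $\sJ$ onto itself.
\item[(c)] \emph{Composition.} If $\Phi$ and $\Phi'$ are asymptotic liftings of composable isomorphisms $\alpha$ and $\beta$, then $\Phi'\Phi$ is one of $\beta\alpha$. Conditions (L1) and (L2) are immediate. For (L3), note that $y=y\Phi'(x')$ and $x'=x'\Phi(x)$ imply $y=y\,\Phi'\Phi(x)$.
\end{enumerate}
\end{remark}

The next two results say that asymptotic liftings exist and are locally unique. They are proved in Subsections~\ref{sec:existence} and~\ref{sec:uniqueness}.

\begin{proposition}\label{prop:existence}
Every isomorphism $\alpha\colon Q(\cM)\to Q(\cN)$ has an asymptotic lifting.
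\end{proposition}

\begin{theorem}\label{thm:uniqueness}
Let $\Phi_1$ and $\Phi_2$ be asymptotic liftings of the same isomorphism $\alpha$. Suppose that $\Phi_1(p)=\Phi_2(p)=q$, where $p\in\cM$ and $q\in\cN$ are nonzero finite projections. Then for every countable set $X\subseteq(p\cM p)_\infty$ there is a unitary $v\in(q\cN q)_\infty$ with
\[
\Phi_2(x)=v\,\Phi_1(x)\,v^*\qquad(x\in X).
\]
\end{theorem}

Two isomorphisms $\theta,\theta'\colon\cM\to\cN$ are \emph{approximately unitarily equivalent}, written $\theta\approx\theta'$, if for every finite projection $p\in\cM$ there are unitaries $v_k\in\cN$ with $\|v_k\theta(x)v_k^*-\theta'(x)\|_2\to0$ for all $x\in p\cM p$. The automorphisms equivalent to the identity form the normal subgroup $\overline{\Inn}(\cM)$ of approximately inner automorphisms. We write $\dot\theta\colon Q(\cM)\to Q(\cN)$ for the isomorphism induced by $\theta$.

Combining the two preceding results with Lemma~\ref{lem:template} gives the main theorem.

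\begin{theorem}\label{thm:main}
Let $\cM$ and $\cN$ be $\IIinf$ factors with separable preduals. Then $Q(\cM)\cong Q(\cN)$ if and only if $\cM\cong\cN$.

More precisely, every isomorphism $\alpha\colon Q(\cM)\to Q(\cN)$ determines an isomorphism $\theta_\alpha\colon\cM\to\cN$ up to approximate unitary equivalence, in such a way that:
\begin{enumerate}
\item[(i)] $\ind(\alpha(u))=\ind(\dot\theta_\alpha(u))$ for every unitary $u\in Q(\cM)$;
\item[(ii)] $\theta_{\beta\alpha}\approx\theta_\beta\theta_\alpha$ whenever $\alpha$ and $\beta$ are composable;
\item[(iii)] $\theta_\alpha\approx\theta$ if $\alpha=\Ad u\circ\dot\theta$ for an isomorphism $\theta\colon\cM\to\cN$ and a unitary $u\in Q(\cN)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Call an isomorphism $\theta\colon\cM\to\cN$ \emph{associated with} $\alpha$ if $\Tr\circ\,\theta=t_\alpha\Tr$ and if, for every asymptotic lifting $\Phi$ of $\alpha$ and every finite projection $p\in\cM$, there is $v\in\cN_\infty$ with
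\begin{equation}\label{eq:associated}
v^*v=\theta(p),\qquad\Phi(x)=v\theta(x)v^*\quad(x\in p\cM p).
\end{equation}
It suffices to check \eqref{eq:associated} for one $\Phi$ and one nonzero $p$. Indeed, any finite projection $p'$ is a finite orthogonal sum $\sum_na_na_n^*$, where the $a_n$ are partial isometries with $a_n^*a_n\le p$. Then $v'=\sum_n\Phi(a_n)v\theta(a_n)^*$ satisfies \eqref{eq:associated} for $p'$. To change $\Phi$, use Remark~\ref{rem:operations}(a) and apply Theorem~\ref{thm:uniqueness} to a countable $\|\cdot\|_2$-dense subset of the unit ball of $p'\cM p'$.

We now construct an associated isomorphism. By Proposition~\ref{prop:existence} and Remark~\ref{rem:operations}(a), there is an asymptotic lifting $\Phi$ with $\Phi(p)=q$ for some nonzero finite projections $p$ and $q$. Put $M=p\cM p$ and $N=q\cN q$. The restriction $\Phi\colon M_\infty\to N_\infty$ is an isomorphism satisfying (CR). All the maps $\Phi^\eta$ are asymptotic liftings of $\alpha$ that send $p$ to $q$, so Theorem~\ref{thm:uniqueness} gives (RI). By Lemma~\ref{lem:template}, there is an isomorphism $\theta_0\colon M\to N$ that is unitarily conjugate to $\Phi|_M$. Identify $\cM$ with $M\vt B(\ell^2)$ and $\cN$ with $N\vt B(\ell^2)$, so that $p$ and $q$ become $1\otimes e_{11}$. Then $\theta_\alpha=\theta_0\otimes\mathrm{id}$ is associated with $\alpha$.

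Suppose that $\theta$ and $\theta'$ are both associated with $\alpha$, and let $p$ be a nonzero finite projection. After a unitary conjugation we may assume $\theta(p)=\theta'(p)=q$. By \eqref{eq:associated}, the restrictions of $\theta$ and $\theta'$ to $p\cM p$ are conjugate by a unitary of $(q\cN q)_\infty$. Hence $\theta\approx\theta'$.

Assertion (i) holds because both sides equal $t_\alpha\ind(u)$. For (ii), let $v$ satisfy \eqref{eq:associated} for $\Phi$, $\theta_\alpha$ and $p$. Let $v'$ satisfy it for an asymptotic lifting $\Phi'$ of $\beta$, the map $\theta_\beta$ and the projection $\theta_\alpha(p)$. Then $\Phi'(v)v'$ satisfies it for $\Phi'\Phi$, $\theta_\beta\theta_\alpha$ and $p$. By Remark~\ref{rem:operations}(c), $\theta_\beta\theta_\alpha$ is associated with $\beta\alpha$. For (iii), observe that $(x_k)_k\mapsto[\theta(x_k)]_k$ is an asymptotic lifting of $\Ad u\circ\dot\theta$.
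\end{proof}

\begin{corollary}\label{cor:aut}
Let $M$ be a $\IIone$ factor with separable predual, and let $\cM=M\vt B(\ell^2)$.
\begin{enumerate}
\item[(i)] There is a surjective homomorphism $\Aut(Q(\cM))\to\Aut(\cM)/\overline{\Inn}(\cM)$ that is trivial on inner automorphisms and sends $\dot\theta$ to the class of $\theta$.
\item[(ii)] Every automorphism of $Q(\cM)$ multiplies the Breuer index by a positive constant. The constants that occur are exactly the elements of the fundamental group of $M$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Theorem~\ref{thm:main}(ii) and (iii). Part (ii) follows from Theorem~\ref{thm:main}(i), since the fundamental group of $M$ consists of the numbers by which automorphisms of $\cM$ scale the trace.
\end{proof}

For example, the group factor of $\bbZ^2\rtimes\mathrm{SL}_2(\bbZ)$ has trivial fundamental group~\cite{Pop}. Every automorphism of the corresponding Calkin algebra therefore preserves the index.

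\begin{remark}
Theorem~\ref{thm:main} does not assert that $\alpha$ itself has the form $\Ad u\circ\dot\theta_\alpha$. In view of the outer automorphisms of the ordinary Calkin algebra constructed in~\cite{PW} from the continuum hypothesis, one should not expect this in $\mathsf{ZFC}$. Our argument also does not decide whether arbitrary $\IIone$ factors are Ulam stable in the trace norm.
\end{remark}

\subsection{Proof of Proposition~\ref{prop:existence}}\label{sec:existence}

Choose isometries $s_{k,i}\in\cM$, for $k\ge1$ and $1\le i\le d_k$, whose range projections are orthogonal and sum to $1$. Put $r_k=\sum_is_{k,i}s_{k,i}^*$. For $g\in\Gamma$, $x\in\ell^\infty(\cM)$ and $a\in\cM$, define
\[
\sigma(g)=\sum_{k,i,j}\rho_k(g)_{ij}\,s_{k,i}s_{k,j}^*,\qquad
\widehat x=\sum_{k,i}s_{k,i}x_ks_{k,i}^*,\qquad
E_k(a)=\frac1{d_k}\sum_is_{k,i}^*as_{k,i}.
\]
Then $\sigma$ is a unitary representation of $\Gamma$, and $x\mapsto\widehat x$ is a unital $*$-homomorphism into its commutant. The map $E=(E_k)_k\colon\cM\to\ell^\infty(\cM)$ satisfies $E(\widehat x)=x$. The representation $\sigma$ extends to the closure $K$ of the image of $\Gamma$ in $\prod_k\U(d_k)$. By Schur's orthogonality relations, $\widehat{E(a)}$ is the Haar average of the conjugates of $a$ under $K$.

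\begin{lemma}\label{lem:coboundary}
If $E(a)=0$, then $a$ lies in the norm-closed linear span of the elements $\sigma(s)^*b\sigma(s)-b$, where $s\in S$ and $b\in\cM$.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, it suffices to show that $\omega(a)=0$ for every $\Gamma$-invariant functional $\omega\in\cM^*$. By uniqueness of the Jordan decomposition, we may assume that $\omega$ is a state.

We use Day's convexity argument. Given $\varepsilon>0$, the normal states $\varphi$ with $|\varphi(a)-\omega(a)|<\varepsilon$ form a convex set that has $\omega$ in its weak$^*$ closure. The corresponding tuples $(\varphi\circ\Ad\sigma(s)-\varphi)_{s\in S}$ thus have $0$ in their weak closure in $(\cM_*)^S$, and hence in their norm closure. We obtain positive $h_n\in L^1(\cM)$ of trace one such that
\[
\Tr(h_na)\to\omega(a),\qquad\|\sigma(s)h_n\sigma(s)^*-h_n\|_1\to0\quad(s\in S).
\]
By the Powers--St\o rmer inequality, the vectors $h_n^{1/2}\in L^2(\cM)$ are almost invariant under conjugation. By \eqref{eq:gap}, there are invariant vectors $\xi_n$ with $\|\xi_n-h_n^{1/2}\|_2\to0$. These are also $K$-invariant, so $\langle a\xi_n,\xi_n\rangle=\langle\widehat{E(a)}\xi_n,\xi_n\rangle=0$. Hence $\omega(a)=0$.
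\end{proof}

Put $\pi(g)=\alpha(\dot\sigma(g))$. These unitaries have index zero, so we may choose unitary lifts $U_s$ and apply Theorem~\ref{thm:kazhdan}. Consider the columns
\[
\iota_k=d_k^{-1/2}(s_{k,1},\dots,s_{k,d_k})^{\mathsf T}.
\]
They satisfy $\iota_k^*\iota_k=1$ and $\iota_k^*(a\otimes1)\iota_k=E_k(a)$. By Schur's lemma, $\iota_k\iota_k^*$ is the projection onto the invariant vectors of $\sigma\otimes\overline{\rho_k}$. Applying $\alpha$ entrywise and using Theorem~\ref{thm:kazhdan}(i), we find
\[
\dot P_k=\alpha(\dot\iota_k)\alpha(\dot\iota_k)^*\ne0 .
\]
Thus $P_k$ is an infinite projection, and there is a column $j_k$ over $\cN$ with $j_k^*j_k=1$ and $j_kj_k^*=P_k$. The element $u_k=\dot\jmath_k^{\,*}\alpha(\dot\iota_k)$ is a unitary of $Q(\cN)$.

Conjugation by the $j_k$ identifies $P\cA P$ with $\cN_\infty$. By Theorem~\ref{thm:kazhdan}(iii), we obtain a unital completely positive map
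\[
\Psi\colon\cM\to\cN_\infty,\qquad\Psi(a)=[j_k^*(b\otimes1)j_k]_k,\quad\text{where }\dot b=\alpha(\dot a).
\]
It is invariant under conjugation by $\sigma(\Gamma)$ and multiplicative on the commutant of $\sigma(\Gamma)$. Hence
\[
\Phi\colon\ell^\infty(\cM)\to\cN_\infty,\qquad\Phi(x)=\Psi(\widehat x),
\]
is a unital $*$-homomorphism. Lemma~\ref{lem:coboundary}, applied to $a-\widehat{E(a)}$, gives
\begin{equation}\label{eq:compression}
\Psi(a)=\Phi(E(a))\qquad(a\in\cM).
\end{equation}
We verify the three conditions of Definition~\ref{def:lifting}.

\begin{proof}[Proof of \textup{(L1)}]
We have $\dot\jmath_k=\alpha(\dot\iota_k)u_k^*$. If $\dot b=\alpha(\dot a)$, then the class of $j_k^*(b\otimes1)j_k$ modulo $J(\cN)$ is therefore obtained by applying $\Ad u_k\circ\alpha$ to the class of $E_k(a)$. For $a=\widehat x$, this is (L1). In particular, Lemma~\ref{lem:coordinates} applies to $\Phi$.
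\end{proof}

\begin{proof}[Proof of \textup{(L2)}]
Let $y\in\sF(\cN)$. By Lemma~\ref{lem:coordinates}(ii), there is a finite projection $p\in\cM$ such that $\Phi(p)$ is represented by projections whose traces exceed the ranks of a representative of $y$. Comparison of projections then gives $y=y'y''^*$ with $y',y''\in\cN_\infty\Phi(p)$. It therefore suffices to treat the case $y=y\Phi(p)$.

Write $y=[y_k]_k$ with $y_k\in q_k\cN q_k$, where the $q_k$ are projections of bounded trace and $[q_k]_k\ge\Phi(p)$. Put $v_k=j_kq_k$. Since $DP=0$ and the ranks of the $v_k$ are bounded, we have $\Tr(v_k^*D_kv_k)\to0$. By Lemma~\ref{lem:flat}, the polar parts $w_k$ of the rows $v_k^\sharp$ satisfy $\|v_k^\sharp-d_k^{-1/2}w_k\|_2\to0$.

We next make their ranges orthogonal. Put $f_k=\bigvee_{l<k}w_lw_l^*$ and $w_k'=(1-f_k)w_k$. The left support of $w'_k$ lies under $f_{k+1}-f_k$, so these supports are pairwise orthogonal. Since $\Tr(w_lw_l^*)\le d_l\Tr(q_l)$, condition \eqref{eq:growth} gives $\|w_k-w'_k\|_2^2\le\Tr(f_k)=o(d_k)$. Thus
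\begin{equation}\label{eq:flat}
\big\|v_k^\sharp-d_k^{-1/2}w'_k\big\|_2\to0 .
\end{equation}
As $w_k'^{\,*}w'_k\le q_k\otimes1$ and $\|v_k^\sharp\|_2^2=\Tr(q_k)$, it follows that
\begin{equation}\label{eq:isometric}
d_k^{-1}\big\|q_k\otimes1-w_k'^{\,*}w'_k\big\|_2^2\le\Tr(q_k)-d_k^{-1}\|w'_k\|_2^2\to0 .
\end{equation}
The orthogonal sum $b=\sum_kw'_k(y_k\otimes1)w_k'^{\,*}$ defines an element of $\cN$, and
\[
bw'_k=w'_k(y_k\otimes1)w_k'^{\,*}w'_k .
\]
By \eqref{eq:flat} and \eqref{eq:isometric}, we get $\|bv_k^\sharp-v_k^\sharp(y_k\otimes1)\|_2\to0$. In terms of columns, this reads $\|(b\otimes1)j_kq_k-j_ky_k\|_2\to0$.

Since $\alpha$ is surjective, there is $a\in\cM$ with $\alpha(\dot a)=\dot b$. We have shown that $\Psi(a)[q_k]_k=y$. Multiplying by $\Phi(p)$ and using \eqref{eq:compression}, we obtain $y=\Phi(E(a)p)$. The sequence $E(a)p$ has bounded rank.
\end{proof}

\begin{proof}[Proof of \textup{(L3)}]
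Every element of $\sJ(\cN)$ has a representative whose terms have finite rank. Passing to right supports, we may assume $y=[f_k]_k$ for finite projections $f_k$. No bound on their traces is assumed.

By lifting projections successively in complementary corners, choose projections $0=e_0\le e_1\le\cdots$ in $\cN$ with $\dot e_l=\alpha(\dot r_1+\dots+\dot r_l)$. By Lemma~\ref{lem:coordinates}(i),
\[
\Psi(r_1+\dots+r_l)=\Phi(1_{\{1,\dots,l\}})=0 .
\]
Thus $((e_l\otimes1)j_k)_k$ is null for each fixed $l$. Choose $l(k)\to\infty$ so slowly that $((e_{l(k)}\otimes1)j_k)_k$ is still null.

Let $g_k$ be the supremum of the left supports of the $d_k$ entries of the column $((1-e_{l(k)})\otimes1)j_kf_k$. This is a finite projection under $1-e_{l(k)}$. Put $b=\bigvee_kg_k$. Then
\[
((1-b)\otimes1)j_kf_k=((1-b)e_{l(k)}\otimes1)j_kf_k
\]
is a null sequence. If $a\in\cM$ satisfies $\alpha(\dot a)=\dot b$, it follows that $\Psi(a)y=y$. Both $\Psi(a)$ and $y$ are self-adjoint, so \eqref{eq:compression} gives $y=y\Phi(E(a))$.

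It remains to show that $E_l(a)\in J(\cM)$ for each $l$. All but finitely many $g_k$ lie under $1-e_l$. Hence $b\le g\vee(1-e_l)$ for some finite projection $g$. The projection $g\vee(1-e_l)-(1-e_l)$ is finite by Kaplansky's formula, so $e_lb$ has finite rank. Applying $\alpha^{-1}$ gives $r_la\in J(\cM)$, and therefore $E_l(a)=E_l(r_la)\in J(\cM)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniqueness}}\label{sec:uniqueness}

Put $M=p\cM p$ and $N=q\cN q$. Rescale the trace of $\cN$ so that $\Tr(q)=1$, and identify $\cN$ with $N\vt B(\ell^2)$ so that $q=1\otimes e_{11}$. For $a\in J(\cN)$ we have
\begin{equation}\label{eq:far}
\lim_{n\to\infty}\|a(1\otimes e_{n1})\|_2=0 .
\end{equation}
Indeed, if $a$ has finite rank, then the squares of these norms sum to $\|a\|_2^2<\infty$. The general case follows by approximation in norm.

By Remark~\ref{rem:operations}(a), the map $G=\Phi_2\Phi_1^{-1}$ is an automorphism of $N_\infty$ satisfying (CR). Theorem~\ref{thm:uniqueness} therefore follows from Theorem~\ref{thm:inner} and the next lemma.

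\begin{lemma}
Let $x^1,\dots,x^r\in M_\infty$, and let $y_k,z_k$ be $r$-tuples of self-adjoint contractions in $N$ with $\Phi_1(x^i)=[y^i_k]_k$ and $\Phi_2(x^i)=[z^i_k]_k$. Then there are $\delta_k$-intertwining families for $(y_k,z_k)$ with $\delta_k\to0$.
\end{lemma}

\begin{proof}
Consider the infinite repeats $Y^i_k=y^i_k\otimes1\in\cN$. Let $u_{1,k}$ and $u_{2,k}$ be the unitaries provided by (L1) for $\Phi_1$ and $\Phi_2$. Choose bounded sequences $(X^i_k)_k$ in $\cM$ and $(c_k)_k$ in $\cN$ with
\[
u_{1,k}\,\alpha(\dot X^i_k)\,u_{1,k}^*=\dot Y^i_k,\qquad\dot c_k=u_{1,k}u_{2,k}^* .
\]
Denote the classes of these sequences by $X^i\in\cM_\infty$ and $Y^i,c\in\cN_\infty$. By (L1), the elements
\[
\Phi_1(X^i)-Y^i,\qquad c\,\Phi_2(X^i)-Y^ic,\qquad1-c^*c
\]
lie in $\sJ(\cN)$. Apply (L3) for $\Phi_2$ to the elements of the last two kinds. We obtain a finite set $A\subseteq\sJ(\cM)$ such that every $s\in\cM_\infty$ with $As=\{0\}$ satisfies
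\begin{equation}\label{eq:annihilate}
\big(c\,\Phi_2(X^i)-Y^ic\big)\Phi_2(s)=0,\qquad(1-c^*c)\Phi_2(s)=0 .
\end{equation}

The set $\Phi_1(A)$ is contained in $\sJ(\cN)$. By \eqref{eq:far}, we can choose integers $n(k)$ so large that $s'=[1\otimes e_{n(k),1}]_k$ satisfies
\[
\Phi_1(A)s'=\{0\},\qquad\big(\Phi_1(X^i)-Y^i\big)s'=0\quad(1\le i\le r).
\]
By (L2), we have $s'=\Phi_1(s)$ for some $s\in\cM_\infty$. Note that $s'^*s'=q$ and $Y^is'=s'\Phi_1(x^i)$. Since $\Phi_1$ is injective, we conclude that
\[
As=\{0\},\qquad s^*s=p,\qquad X^is=sx^i .
\]
Now put $W=c\,\Phi_2(s)$. By \eqref{eq:annihilate}, we have $W^*W=\Phi_2(s^*s)=q$ and
\[
Y^iW=c\,\Phi_2(X^is)=c\,\Phi_2(sx^i)=W\Phi_2(x^i).
\]

Represent $W$ by contractions $W_k=W_kq=\sum_nw_{k,n}\otimes e_{n1}$, where $w_{k,n}\in N$. Then $\sum_nw_{k,n}^*w_{k,n}\le1$. Null sequences of bounded rank tend to zero in $\|\cdot\|_2$, so the two identities for $W$ give
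\[
\sum_n\|w_{k,n}\|_2^2\to1,\qquad\sum_{i,n}\|y^i_kw_{k,n}-w_{k,n}z^i_k\|_2^2\to0 .
\]
For each $k$, a sufficiently large finite part of $(w_{k,n})_n$ is the required family.
\end{proof}

\section{Stable coronas of \texorpdfstring{$C^*$}{C*}-algebras}\label{sec:coronas}

Let $\cK$ be the algebra of compact operators on $\ell^2$. The \emph{stable corona} of a $C^*$-algebra $A$ is $\Mult(A\otimes\cK)/(A\otimes\cK)$, where $\Mult$ denotes the multiplier algebra. Theorem~\ref{thm:main} gives an invariant of stable coronas, because Calkin algebras of $\IIinf$ factors occur among their quotients.

\begin{lemma}\label{lem:lusin}
Let $A$ be a weakly dense unital $C^*$-subalgebra of a $\IIone$ factor $M$ with separable predual, and let $\cM=M\vt B(\ell^2)$. The inclusion $\Mult(A\otimes\cK)\subseteq\cM$ induces a surjection from the stable corona of $A$ onto $Q(\cM)$. Its kernel is a maximal ideal.
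\end{lemma}

\begin{proof}
The map is well defined since $A\otimes\cK\subseteq J(\cM)$. Let $x\in\cM$, and put $p_n=1\otimes(e_{11}+\dots+e_{nn})$. Choose integers $0=n_0<n_1<\cdots$ with
\[
\|(1-p_{n_{l+1}})xp_{n_l}\|_2+\|p_{n_l}x(1-p_{n_{l+1}})\|_2<2^{-l},
\]
and put $f_l=p_{n_l}-p_{n_{l-1}}$. Then $x-\sum_{|l-m|\le1}f_lxf_m$ has finite $\|\cdot\|_2$-norm. By Kaplansky's density theorem, there are $a_{lm}\in f_l(A\otimes\cK)f_m$ with
\[
\|a_{lm}\|\le\|x\|,\qquad\|a_{lm}-f_lxf_m\|_2<2^{-l}.
\]
The tridiagonal sum $a=\sum_{|l-m|\le1}a_{lm}$ converges strictly in $\Mult(A\otimes\cK)$, and $\|x-a\|_2<\infty$. By Chebyshev's inequality, $x-a\in J(\cM)$. This proves surjectivity.

Finally, $Q(\cM)$ is simple. Indeed, the ideal generated by an element outside $J(\cM)$ contains an infinite projection, and every infinite projection of $\cM$ is equivalent to $1$.
\end{proof}

We use the following result of R\o rdam~\cite{Ror}. If $A$ is a simple, unital, exact, infinite-dimensional $C^*$-algebra with a unique tracial state and strict comparison of positive elements, then its stable corona has exactly one nontrivial closed ideal. In particular, it has a unique maximal ideal.

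\begin{theorem}\label{thm:corona}
Let $A$ and $B$ be separable, simple, unital, exact, infinite-dimensional $C^*$-algebras, each with a unique tracial state and strict comparison. Let $M$ and $N$ be the $\IIone$ factors generated by their tracial GNS representations. If the stable coronas of $A$ and $B$ are isomorphic, then
\[
M\vt B(\ell^2)\cong N\vt B(\ell^2).
\]
\end{theorem}

\begin{proof}
An isomorphism of the stable coronas matches their unique maximal ideals. By Lemma~\ref{lem:lusin}, it induces an isomorphism $Q(M\vt B(\ell^2))\to Q(N\vt B(\ell^2))$. Now apply Theorem~\ref{thm:main}.
\end{proof}

Theorem~\ref{thm:corona} applies, for instance, to the reduced $C^*$-algebras of non-elementary torsion-free hyperbolic groups, for which strict comparison was proved in~\cite{AGKP}. Within this class, the stable corona of $C^*_r(\Lambda)$ determines the group factor $L(\Lambda)$ up to stable isomorphism, with no set-theoretic assumption.

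\end{document}
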